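\documentclass[11pt,reqno]{amsart}
\usepackage{amsthm,amssymb,mathtools,enumerate}
\usepackage[margin=1in]{geometry}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{question}[theorem]{Question}
\DeclareMathOperator{\ex}{ex}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\begin{document}
\title[Ramsey exponents beyond the $2$-density]{Ramsey exponents beyond the $2$-density for bipartite graphs of large girth}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{05C55, 05C35, 05D10, 05C80}
\keywords{off-diagonal Ramsey numbers, Ramsey size-linear graphs, random geometric graphs, rooted trees}
\begin{abstract}
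For every real $\gamma>1$ there is $\varepsilon>0$ for which we construct bipartite graphs $H$, of bounded degree and arbitrarily large girth, with
$$m_2(H)<\gamma-\varepsilon\qquad\text{and}\qquad r(H,K_N)>N^{\gamma+\varepsilon}\quad\text{for all large }N.$$
Here $m_2$ is the $2$-density, the exponent in the classical probabilistic lower bound.
The case $\gamma=2$ shows that the sparsity criterion for Ramsey size-linearity proposed by Erd\H{o}s, Faudree, Rousseau and Schelp fails for bipartite graphs of large girth, by a margin independent of the girth.
The $H$-free graph is a random geometric graph on a sphere.
A one-sided eigenvalue bound controls its independent sets, and a Gaussian change of measure excludes a bounded number of layers of rooted trees.
\end{abstract}
\maketitle

\section{Introduction}

For a graph $H$, let $r(H,K_N)$ be the least $n$ such that every $H$-free graph on $n$ vertices has an independent set of size $N$. The \emph{$2$-density} of $H$ is
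$$m_2(H)=\max\left\{\frac{e(J)-1}{v(J)-2}:J\subseteq H,\ v(J)\ge3\right\}.$$
If $H$ contains a cycle, the probabilistic method of Spencer \cite{Spencer} gives
\begin{equation}\label{eq:random}
r(H,K_N)\ge N^{m_2(H)-o(1)}.
\end{equation}
Larger exponents have been obtained for cliques \cite{MaV,Bradac} and for odd cycles \cite{CMMV,CJMPS}. Those arguments use short odd cycles in the forbidden graph.

Erd\H{o}s, Faudree, Rousseau and Schelp \cite{EFRS} call $H$ \emph{Ramsey size-linear} if $r(H,F)=O(e(F))$ over all graphs $F$ without isolated vertices. By \eqref{eq:random}, this requires $m_2(H)\le2$, or equivalently that every subgraph on $v\ge2$ vertices has at most $2v-3$ edges. They asked whether this condition is also sufficient. Positive results for several classes of graphs appear in \cite{EFRS,BSS,BGS}.

The most favourable setting for such a criterion is that of bipartite graphs of large girth, with some room to spare in the density. We show that the $2$-density fails to predict the Ramsey exponent even there, and that this happens at every exponent.

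\begin{theorem}\label{thm:main}
For every real $\gamma>1$ there are $\varepsilon>0$ and $\Delta$ with the following property. For every $g$ there is a bipartite, $\lceil\gamma\rceil$-degenerate graph $H$, of maximum degree at most $\Delta$ and girth greater than $g$, such that
$$m_2(H)<\gamma-\varepsilon\qquad\text{and}\qquad r(H,K_N)>N^{\gamma+\varepsilon}$$
for all sufficiently large $N$.
\end{theorem}

Since $K_N$ has fewer than $N^2$ edges, the case $\gamma=2$ has the following consequence.

\begin{corollary}\label{cor:size}
There are $\varepsilon>0$ and $\Delta$ such that some bipartite $2$-degenerate graphs $H$, of arbitrarily large girth, with maximum degree at most $\Delta$ and $m_2(H)<2-\varepsilon$, are not Ramsey size-linear.
\end{corollary}

Likewise, for every $d\ge2$ the estimate $r(H,K_N)=O(N^d)$ fails for some $d$-degenerate bipartite graphs of arbitrarily large girth.

The closest earlier work is OpenAI's counterexample to Erd\H{o}s's degeneracy conjecture \cite{OpenAI}. It excludes a layered $2$-degenerate graph from a random sample of a bipartite Hamming-distance graph, by showing that a potential must change from each layer to the next. We use this idea of layers and a potential. An extremal construction alone gives no Ramsey bound, however, since a dense $H$-free graph can have independent sets of linear size. The gain over the random exponent is also small, so the independence number must be almost as small as the edge density permits.

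Our graph is a random set of points on a high-dimensional sphere, with two points adjacent when their inner product is at least a small constant $\rho$. Random sphere graphs were used in Ramsey theory, at constant density, by Ma, Shen and Xie \cite{MSX}. Here the density $p$ is exponentially small in the dimension. The adjacency operator has large positive eigenvalues, so the usual mixing estimates are of no use. On the other hand, its negative eigenvalues are smaller in absolute value than any prescribed power of $p$ once $\rho$ is small. This follows from the location of the zeros of Gegenbauer polynomials, as in the bound of Kabatiansky and Levenshtein \cite{KL}. Counting independent sets and then sampling, as in Alon and R\"odl \cite{AR} and Mubayi and Verstra\"ete \cite{MuV}, gives independence number $O(p^{-1}\log(1/p))$.

The forbidden graph is built in layers from the balanced rooted trees of Bukh and Conlon \cite{BC}. If the roots of a tree are nearly orthogonal, completing the tree is exponentially less likely than in a binomial random graph of density $p$. A large layer can therefore be embedded only if its roots have a common bias. Passing half of this bias to the next layer costs more than it saves. The bias must thus decay geometrically, and after boundedly many layers the embedding cannot continue. The estimates are uniform in the size of the tree, which lets us treat every real $\gamma$ and leave a margin on both sides of it.

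Our $\varepsilon$ is very small, and the method does not decide the cases of $K_{3,3}$ and the cube raised in \cite{EFRS}. It also leaves the following question.

\begin{question}
What is the supremum of the numbers $c$ such that every bipartite graph $H$ of sufficiently large girth with $m_2(H)\le c$ is Ramsey size-linear?
\end{question}

Corollary~\ref{cor:size} shows that it is strictly less than $2$. Section~\ref{sec:further} gives two more consequences of Theorem~\ref{thm:main}.

\section{Rooted trees and standard tools}

An embedding is an injective homomorphism, and logarithms are natural. The norm of a matrix is its operator norm. The norm of a tuple of vectors $u=(u_j)$ is $\|u\|=(\sum_j\|u_j\|^2)^{1/2}$.

Fix $\gamma>1$ and put
$$k=\lceil\gamma\rceil+1,\qquad \ell=\left\lceil\frac2{\gamma-1}\right\rceil+2,\qquad \omega=2\gamma+3.$$
Choose $\rho>0$ so small that
\begin{equation}\label{eq:rho}
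\delta:=2k\rho\le\frac1{128k}\qquad\text{and}\qquad \log\frac4{\rho^2}\ge8(\omega+2),
\end{equation}
and set
\begin{equation}\label{eq:kappa}
I=-\tfrac12\log(1-\rho^2)\le\rho^2,\qquad \kappa=\frac{\rho^{2\ell}}{8\ell}.
\end{equation}
All these constants depend only on $\gamma$.

Let $\xi=b/a$ be a rational number with $(\gamma+1)/2\le\xi\le\gamma$, where $a,b$ are positive integers. Put $d_i=\lfloor i\xi\rfloor-\lfloor(i-1)\xi\rfloor$. Following \cite{BC}, form a tree $F$ from a path $v_1\cdots v_a$ by attaching $d_1$ leaves to $v_1$, and $d_i-1$ leaves to $v_i$ for each $i\ge2$. The attached leaves are the \emph{roots} $R=\{r_1,\dots,r_s\}$, and the vertices of $A=\{v_1,\dots,v_a\}$ are \emph{internal}. Write $\nu(j)\in A$ for the neighbour of $r_j$. The tree has $b$ edges and maximum degree at most $k$.

\begin{lemma}\label{lem:tree}
The tree $F$ has the following properties.
\begin{enumerate}[(i)]
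\item For every $S\subseteq A$, the set $S\cup R$ induces at most $\xi|S|$ edges.
\item We have $s\ge\max\{2,a/\ell\}$, and every root is within distance $\ell$ of another root.
\end{enumerate}
\end{lemma}

\begin{proof}
For (i) it suffices to consider a subpath $S=\{v_i,\dots,v_j\}$. If $i=1$, the number of edges is $\lfloor j\xi\rfloor$. Otherwise it is $\lfloor j\xi\rfloor-\lfloor(i-1)\xi\rfloor-1$. Both are at most $\xi|S|$.

For (ii), we have $s=b-a+1\ge2$ and $s>(\xi-1)a\ge a/\ell$. The vertex $v_1$ is adjacent to a root. Since $(\ell-2)(\xi-1)\ge1$, so is at least one of any $\ell-2$ consecutive vertices among $v_2,\dots,v_a$. Hence consecutive roots along the path are at distance at most $\ell$.
\end{proof}

We use two standard results.

\begin{lemma}[Kohayakawa--Lee--R\"odl--Samotij {\cite[Lemma~3.1]{KLRS}}]\label{lem:KLRS}
Let $\Gamma$ be a graph on $M$ vertices, let $f,M'$ be positive integers, and let $0<\lambda\le1$ satisfy $Me^{-\lambda f}\le M'$. Suppose that every set $X$ of at least $M'$ vertices induces at least $\lambda\binom{|X|}2$ edges. Then, for every $j\ge0$, the number of independent sets of size $f+j$ is at most $\binom Mf\binom{M'}j$.
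\end{lemma}

\begin{lemma}[Grothendieck's inequality, with Krivine's bound \cite{Krivine}]\label{lem:groth}
Let $(c_{uv})$ be a real matrix with $|\sum c_{uv}\phi_u\psi_v|\le\eta$ for all choices of signs $\phi_u,\psi_v$. Then $|\sum c_{uv}\ip{x_u}{y_v}|\le2\eta$ for all unit vectors $x_u,y_v$ in any Euclidean space.
\end{lemma}

\section{Spherical caps and local density}

Let $\sigma$ be the uniform probability measure on $S^{m-1}\subset\mathbb R^m$. Call $x,y\in S^{m-1}$ \emph{adjacent} if $\ip xy\ge\rho$. The inner product of two independent uniform points has a law $\tau$ with density proportional to $(1-z^2)^{(m-3)/2}$. Thus the probability of adjacency is
\begin{equation}\label{eq:p}
p=p_m=e^{-(I+o(1))m}.
\end{equation}
Unless stated otherwise, asymptotic notation refers to $m\to\infty$. Let $G(n,m)$ be the graph of this adjacency relation on $n$ independent uniform points.

\begin{lemma}[Local density]\label{lem:local}
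For large $m$, every measurable $X\subseteq S^{m-1}$ with $\sigma(X)\ge p^\omega$ satisfies
$$(\sigma\times\sigma)\{(x,y)\in X^2:\ip xy\ge\rho\}\ge\frac p2\,\sigma(X)^2.$$
\end{lemma}

\begin{proof}
We use standard facts on spherical harmonics; see \cite{DX}. The integral operator with kernel $\mathbf 1[\ip xy\ge\rho]$ acts on the harmonics of degree $j$ as the scalar
$$\lambda_j=\int_\rho^1Q_j\,d\tau,$$
where the $Q_j$ are the orthogonal polynomials of $\tau$, normalized by $Q_j(1)=1$. In particular $\lambda_0=p$. The dimension $N_j$ of this space of harmonics is nondecreasing in $j$. It is at least $\binom mj$, since multilinear monomials are harmonic. Computing the Hilbert--Schmidt norm gives $\sum_jN_j\lambda_j^2=p\le1$.

The zeros of $Q_j$ are the eigenvalues of the $j\times j$ symmetric tridiagonal matrix with zero diagonal and off-diagonal entries $\alpha_1,\dots,\alpha_{j-1}$, where
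$$\alpha_i^2=\frac{i(i+m-3)}{(2i+m-2)(2i+m-4)}\le\frac im.$$
They are therefore at most $2\sqrt{(j-1)/m}$. Put $j_0=\lceil\rho^2m/4\rceil$. For $j\le j_0$ the polynomial $Q_j$ is positive on $[\rho,1]$, so $\lambda_j\ge0$. For $j>j_0$, equations \eqref{eq:rho}--\eqref{eq:p} give
$$|\lambda_j|\le\binom m{j_0}^{-1/2}\le\left(\frac{j_0}m\right)^{j_0/2}\le e^{-(\omega+2)\rho^2m+o(m)}\le\tfrac12p^{\omega+1}.$$
Expanding $\mathbf 1_X$ in harmonics, we see that the measure in the statement is at least $p\sigma(X)^2-\frac12p^{\omega+1}\sigma(X)$.
\end{proof}

\begin{proposition}[Independent sets]\label{prop:alpha}
Put $\theta=p^\omega$ and $f=\lceil4p^{-1}\log(1/\theta)\rceil$. If $n\le p^{-(\gamma+1)}$, then with probability $1-o(1)$ the graph $G(n,m)$ has no independent set of size $2f$.
\end{proposition}

\begin{proof}
Fix a large $m$, and let $\pi$ be the probability that $2f$ independent uniform points are pairwise nonadjacent. We bound $\pi$ using an auxiliary graph $\Gamma=G(M,m)$ with $M\to\infty$.

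The set of pairs with $\ip xy=\rho$ is null. We can therefore partition the sphere into finitely many cells so that the products of two cells on which adjacency is not constant have total measure less than $p\theta^2/2$. With probability tending to one, each cell $C$ contains $(\sigma(C)+o_M(1))M$ vertices of $\Gamma$. On this event, for any $Y\subseteq V(\Gamma)$ there is a measurable set $X$ with $\sigma(X\cap C)=|Y\cap C|/M+o_M(1)$ for every cell, uniformly in $Y$. If $|Y|\ge2\theta M$, Lemma~\ref{lem:local} gives
$$2e(\Gamma[Y])\ge\frac p2|Y|^2-\left(\frac{p\theta^2}2+o_M(1)\right)M^2\ge\frac p4|Y|^2.$$
Lemma~\ref{lem:KLRS} then applies with $\lambda=p/4$ and $M'=\lceil2\theta M\rceil$. The expected proportion of $2f$-sets that are independent in $\Gamma$ is $\pi$, so
$$\pi\le\lim_{M\to\infty}\binom Mf\binom{\lceil2\theta M\rceil}f\binom M{2f}^{-1}=\binom{2f}f(2\theta)^f\le(8\theta)^f.$$
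The expected number of independent $2f$-sets in $G(n,m)$ is thus at most $(8n^2\theta)^f\le(8p)^f=o(1)$.
\end{proof}

\section{An obstruction for layered graphs}

\subsection{Layers of rooted trees}

Put
\begin{equation}\label{eq:eta}
\eta=\frac\kappa{2s^2},\qquad D=\frac{8(s(\gamma+1)+1)}\kappa,
\end{equation}
and fix an integer $t$ with $4^{t-1}\kappa>s$.

Let $V_1,\dots,V_s$ be vertex sets of a common size $P$, which we call \emph{pools}. Some of them may coincide. A \emph{layer} on these pools consists of $T$ copies of $F$ with new, pairwise disjoint sets of internal vertices, where in each copy the roots are distinct and $r_j$ lies in $V_j$. Write $r_j^c$ and $v^c$ for the vertices of the $c$th copy. The \emph{output pools} of the layer are
$$V_j'=\{\nu(j)^c:1\le c\le T\}\qquad(1\le j\le s).$$

Call the layer \emph{mixing} if $T\ge DP$ and the following holds. Whenever unit vectors $x_v$ are assigned to the pool vertices, the pool means $u_j=P^{-1}\sum_{v\in V_j}x_v$ satisfy
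\begin{equation}\label{eq:mix}
\left|\frac1T\sum_c\ip{x_{r_i^c}}{x_{r_j^c}}-\ip{u_i}{u_j}\right|\le\eta\quad(i\ne j),
\qquad
\left\|\frac1T\sum_cx_{r_j^c}-u_j\right\|\le\eta .
\end{equation}
A \emph{tower} starts with $s$ disjoint pools of isolated vertices. It has $t$ mixing layers, the first built on these pools and each later one on the output pools of its predecessor.

\begin{lemma}[Sparse towers]\label{lem:tower}
There is $\Delta=\Delta(\gamma,a,b)$ such that, for every $g\ge2$, some tower $H$ has maximum degree at most $\Delta$ and girth greater than $g$, is bipartite and $\lceil\gamma\rceil$-degenerate, and satisfies $m_2(H)<\xi$.
\end{lemma}

\begin{proof}
Choose an integer $D_0\ge2D$ so that $2s^24^Pe^{-D_0P\eta^2/128}<1/4$ for all $P\ge1$. Then choose an integer $\Delta\ge k$ with $s(k+sD_0)/\Delta\le\eta/80$. Take the initial pools so large that $s^2\Delta^{g+1}/P\le\eta/80$. Pool sizes will only increase.

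To construct a layer on pools of size $P$, draw $D_0P$ independent uniform tuples from $V_1\times\dots\times V_s$ and process them in order. Reject a tuple if, in the current graph, one of its entries has degree at least $\Delta$, or two of its entries are at distance at most $g$ (possibly equal). Otherwise attach a copy of $F$ with these roots.

The maximum degree never exceeds $\Delta$. Every pool vertex has degree at most $k$ before this layer is begun, so the degrees in a pool always sum to at most $(k+sD_0)P$. Conditional on the past, a tuple is therefore rejected with probability at most
$$\frac{s(k+sD_0)}\Delta+\frac{s^2\Delta^{g+1}}P\le\frac\eta{40}.$$
By Markov's inequality, with probability at least $1/2$ the proportion rejected is at most $\eta/20$.

For $i\ne j$ and sign functions $\phi$ on $V_i$ and $\psi$ on $V_j$, consider the average of $\phi(z_i)\psi(z_j)$ over all drawn tuples $z$. By Hoeffding's inequality and the choice of $D_0$, with probability greater than $3/4$ all these averages are within $\eta/8$ of their expectations. Fix an outcome with both properties. Then $T\ge DP$, and discarding the rejected tuples changes each average by at most $\eta/10$. Since $\eta/8+\eta/10<\eta/2$, Lemma~\ref{lem:groth} gives the first part of \eqref{eq:mix}. Applying the same lemma with a constant unit vector on one side gives the second part.

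Given a cycle of $H$, consider the last copy of $F$ that contributes an edge to it. The cycle contains a path of earlier edges between two distinct roots of that copy, and this path has length greater than $g$. This proves the girth assertion.

Let $\chi:V(F)\to\mathbb Z_2$ be a proper colouring. Give the $j$th initial pool colour $\chi(r_j)+1$, and give each copy of $v\in A$ in layer $i$ colour $\chi(v)+i$. The $j$th output pool of layer $i$ then has colour $\chi(r_j)+i+1$, so this colouring of $H$ is proper. Order the vertices by time of construction, using the order $v_1,\dots,v_a$ within each copy. A copy of $v_i$ has $d_i\le\lceil\gamma\rceil$ earlier neighbours, which gives the degeneracy bound.

Finally, put $\Phi(J)=\xi v(J)-e(J)$. A forest $J$ with at least three vertices has $\Phi(J)\ge3\xi-2$. If $J\subseteq H$ contains a cycle, build $J$ by following the construction of $H$ one copy of $F$ at a time. By Lemma~\ref{lem:tree}(i), $\Phi$ never decreases. Just before the first cycle appears, we have a forest containing a path of length greater than $g$. Hence $\Phi(J)\ge3\xi-2>2\xi-1$ for every $J\subseteq H$ with $v(J)\ge3$, and this says that $m_2(H)<\xi$.
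\end{proof}

\subsection{The cost of one tree}

Let $\Sigma=(\rho^{\dist(u,v)})_{u,v\in V(F)}$. This is the covariance matrix of the Gaussian Markov process on $F$ with standard normal marginals and correlation $\rho$ along each edge. Its density, relative to independent standard normal variables, is the product over the edges of the corresponding two-variable density ratios. Thus, with $K=\Sigma^{-1}$,
\begin{equation}\label{eq:K}
\det\Sigma=e^{-2bI},\qquad
z^{\mathsf T}(K-\Id)z=\sum_{uv\in E(F)}\frac{\rho^2(z_u^2+z_v^2)-2\rho z_uz_v}{1-\rho^2}.
\end{equation}
Bounding row sums gives $\|K-\Id\|\le k\rho/(1-\rho)\le\delta$. Let $\Sigma_R$ be the principal submatrix of $\Sigma$ on the roots, and put $L=\Sigma_R^{-1}$. By interlacing, $\|L-\Id\|\le\delta$ as well.

Conditional on the root values $z_R$, the internal values are Gaussian with mean $Bz_R$ and covariance $K_{AA}^{-1}$, where $B=-K_{AA}^{-1}K_{AR}$. We have
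\begin{equation}\label{eq:B}
\|B\|\le2\delta,\qquad \|K_{AA}^{-1}\|\le2.
\end{equation}
Run this conditional process independently in each of $m$ coordinates. For given root vectors $y_r\in\mathbb R^m$, let $\Lambda(y)$ be the density of the resulting vectors $(y_v)_{v\in A}$ relative to independent standard Gaussian vectors.

\begin{lemma}[Likelihood ratio]\label{lem:ratio}
Let $x_v$, $v\in V(F)$, be unit vectors with $\ip{x_u}{x_v}\ge\rho$ for every edge $uv$ of $F$. If $y_v=(1+O(m^{-1/3}))\sqrt m\,x_v$ for all $v$, then
$$\frac1m\log\Lambda(y)\ge bI+a\kappa+\frac12\sum_{i\ne j}L_{ij}\ip{x_{r_i}}{x_{r_j}}-o(1),$$
uniformly in the vectors $x_v$.
\end{lemma}

\begin{proof}
Let $W$ be the Gram matrix of the $x_v$. Dividing the density ratio for the whole tree by that for its roots gives
$$\frac2m\log\Lambda(y)=-\log\det\Sigma-\tr\bigl((K-\Id)W\bigr)+\log\det\Sigma_R+\tr\bigl((L-\Id)W_R\bigr)+o(1).$$
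By \eqref{eq:K}, the first term is $2bI$, and each edge contributes $2\rho(W_{uv}-\rho)/(1-\rho^2)\ge0$ to the second. The last two terms add up to
$$\sum_\lambda(\lambda-1-\log\lambda)+\sum_{i\ne j}L_{ij}\ip{x_{r_i}}{x_{r_j}},$$
where $\lambda$ runs over the eigenvalues of $L$. For $|\lambda-1|\le1/10$ we have $\lambda-1-\log\lambda\ge\frac14(\lambda^{-1}-1)^2$. By Lemma~\ref{lem:tree}(ii), the first sum is therefore at least
$$\tfrac14\tr\bigl((\Sigma_R-\Id)^2\bigr)\ge\tfrac14s\rho^{2\ell}\ge\frac{a\rho^{2\ell}}{4\ell}=2a\kappa,$$
as required.
\end{proof}

The term $bI$ is the cost of $b$ independent edges. The additional cost $a\kappa$ can be offset only by correlations between the roots.

\subsection{From one tree to a layer}

Suppose that the vertices of a layer and its pools are placed on $S^{m-1}$. Let $u=(u_j)$ be the tuple of pool means, and $u'$ the tuple of means of the output pools. Call the placement \emph{exceptional} if the ends of every edge of the layer are adjacent and
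$$\|u\|^2\le\kappa\qquad\text{or}\qquad\|u'\|\ge\tfrac12\|u\|.$$

\begin{proposition}[Exceptional placements]\label{prop:layer}
Fix a mixing layer with $T$ copies of $F$. Place its pool vertices arbitrarily on $S^{m-1}$, and place its $aT$ internal vertices independently and uniformly. The probability of an exceptional placement is at most
$$\exp\bigl(am-(bI+a\kappa/2)Tm+o(m)\bigr),$$
uniformly in the positions of the pool vertices.
\end{proposition}

\begin{proof}
Write $x_v$ for the position of $v$. For a pool vertex put $y_v=\sqrt m\,x_v$. Generate the internal positions as $x_v=y_v/\|y_v\|$, where the $y_v$ are independent standard Gaussian vectors, and denote their law by $\Pr_0$. Let $\mathcal E$ be the event that the placement is exceptional and that $\bigl|\|y_v\|/\sqrt m-1\bigr|\le m^{-1/3}$ for every internal vertex. The lengths are independent of the directions, and they satisfy this condition with probability $1-o(1)$. It therefore suffices to bound $\Pr_0(\mathcal E)$.

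Let $\Pr_1$ be the law under which the copies of $F$ independently follow the conditional Markov process above. The off-diagonal part of $L$ has norm at most $2\delta$, so
$$\frac12\sum_{i\ne j}L_{ij}\ip{u_i}{u_j}\ge-\delta\|u\|^2.$$
Sum Lemma~\ref{lem:ratio} over the copies and apply \eqref{eq:mix}. Since $s^2\eta/2=\kappa/4$, on $\mathcal E$ we obtain
$$\frac1{Tm}\log\frac{d\Pr_1}{d\Pr_0}\ge bI+a\kappa-\frac\kappa4-\delta\|u\|^2-o(1).$$
Consequently
\begin{equation}\label{eq:change}
\Pr\nolimits_0(\mathcal E)\le\exp\Bigl(-\bigl(bI+\tfrac34a\kappa-\delta\|u\|^2\bigr)Tm+o(m)\Bigr)\Pr\nolimits_1(\mathcal E).
\end{equation}
If $\|u\|^2\le\kappa$, this proves the proposition.

Suppose that $\|u\|^2>\kappa$. Put
$$\bar u_j=\frac1T\sum_cx_{r_j^c},\qquad w_v=\frac1{T\sqrt m}\sum_cy_{v^c}\quad(v\in A),\qquad \zeta=w-B\bar u.$$
By \eqref{eq:mix}, $\|\bar u\|\le\|u\|+\eta\sqrt s\le\frac32\|u\|$. On $\mathcal E$ we have $\|u'\|\ge\|u\|/2$ and $u_j'=w_{\nu(j)}+o(1)$. Each internal vertex of $F$ is adjacent to at most $k$ roots, so $\|w\|\ge\|u\|/(2\sqrt k)-o(1)$. By \eqref{eq:B} and \eqref{eq:rho}, for large $m$ the event $\mathcal E$ implies
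$$\|\zeta\|\ge\frac{\|u\|}{2\sqrt k}-3\delta\|u\|-o(1)\ge\frac{\|u\|}{4\sqrt k}.$$

Under $\Pr_1$, the vector $\sqrt{Tm}\,\zeta\in\mathbb R^{am}$ is a centred Gaussian whose covariance is at most $2\,\Id$. Hence $\mathbb E_1\exp(Tm\|\zeta\|^2/8)\le2^{am/2}$, and Markov's inequality gives
$$\Pr\nolimits_1(\mathcal E)\le2^{am/2}\exp\left(-\frac{Tm\|u\|^2}{128k}\right)\le\exp\bigl(am-\delta\|u\|^2Tm\bigr).$$
Substituting this in \eqref{eq:change} completes the proof.
\end{proof}

\subsection{Tower avoidance with small independent sets}

\begin{theorem}[The geometric construction]\label{thm:construction}
Let $H$ be a fixed tower, and put $\beta=\xi+\kappa/4$ and $n=\lfloor p^{-\beta}\rfloor$. With probability $1-o(1)$, the graph $G(n,m)$ is $H$-free and has independence number $O(p^{-1}\log(1/p))$.
\end{theorem}

\begin{proof}
Since $\beta\le\gamma+1$, Proposition~\ref{prop:alpha} bounds the independence number.

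Consider one layer of $H$, with pool size $P$ and $T\ge DP$ copies. Together with its pools it has at most $sP+aT$ vertices. By Proposition~\ref{prop:layer} and \eqref{eq:p}, the expected number of injections of these vertices into $G(n,m)$ that give an exceptional placement is at most $e^{(Z+o(1))m}$, where
$$Z=(sP+aT)\beta I+a-(bI+a\kappa/2)T.$$
Using $a\xi=b$, $I\le1$ and \eqref{eq:eta}, we find that
$$Z\le sP(\gamma+1)+a-\frac{a\kappa T}4<0.$$
There are only $t$ layers. With probability $1-o(1)$, therefore, no layer has an exceptional placement on distinct vertices of $G(n,m)$.

Suppose that this holds and that $H$ embeds in $G(n,m)$. Let $u^{(i)}$ be the tuple of means of the pools on which layer $i$ is built. Then $\|u^{(1)}\|^2\le s$, and $\|u^{(i+1)}\|<\frac12\|u^{(i)}\|$ for $i<t$. It follows that $\|u^{(t)}\|^2\le4^{1-t}s<\kappa$. The last layer is then exceptional, a contradiction.
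\end{proof}

\section{Ramsey exponents beyond the $2$-density}

The constant $\kappa$ was fixed before the rational number $\xi$. We can therefore place $\gamma$ strictly between $\xi$ and $\xi+\kappa/4$.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Put $\varepsilon=\kappa/16$ and choose a rational number $\xi=b/a$ in $(\gamma-2\varepsilon,\gamma-\varepsilon)$. Since $\kappa\le1/(8\ell)\le(\gamma-1)/16$, we have $\xi\ge(\gamma+1)/2$. Take $\Delta$ from Lemma~\ref{lem:tower}. Given $g$, which we may assume is at least $2$, let $H$ be the tower supplied by that lemma. It has all the required structural properties, and $m_2(H)<\xi<\gamma-\varepsilon$.

The exponent in Theorem~\ref{thm:construction} is $\beta=\xi+4\varepsilon>\gamma+2\varepsilon$. For every large $m$, that theorem gives an $H$-free graph with $e^{(\beta I+o(1))m}$ vertices and independence number at most $e^{(I+o(1))m}$. Fix $c<1$ with $c\beta>\gamma+\varepsilon$. For large $N$, take $m=\lfloor cI^{-1}\log N\rfloor$. The resulting graph has more than $N^{\gamma+\varepsilon}$ vertices and no independent set of size $N$.
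\end{proof}

\section{Further applications}\label{sec:further}

Call a graph \emph{minimally non-size-linear} if it is not Ramsey size-linear but all its proper subgraphs are. Wigderson \cite{Wigderson} proved that there are infinitely many such graphs, starting from graphs of large girth with $2$-density greater than $2$. With Corollary~\ref{cor:size}, his argument gives infinitely many below that density.

\begin{corollary}
There are $\varepsilon>0$ and $\Delta$ such that infinitely many minimally non-size-linear graphs are bipartite and $2$-degenerate, with maximum degree at most $\Delta$ and $2$-density less than $2-\varepsilon$.
\end{corollary}

\begin{proof}
Take a graph of girth greater than $g$ from Corollary~\ref{cor:size}, and pass to a minimal subgraph that is not Ramsey size-linear. The listed properties are inherited. Forests are Ramsey size-linear \cite{EFRS}, so this subgraph contains a cycle and has more than $g$ vertices. Now let $g\to\infty$.
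\end{proof}

The deletion method gives $\ex(n,H)=\Omega(n^{2-1/m_2(H)})$. Our graphs also exceed this bound by a power of $n$ that does not depend on the girth.

\begin{corollary}
The graphs in Theorem~\ref{thm:main} satisfy $\ex(n,H)=\Omega\bigl(n^{2-1/(\gamma+\varepsilon)}\bigr)$.
\end{corollary}

\begin{proof}
For large $n$, put $N=\lceil n^{1/(\gamma+\varepsilon)}\rceil$. Theorem~\ref{thm:main} gives an $H$-free graph on $n$ vertices with independence number less than $N$. By Tur\'an's theorem, it has at least $n^2/(2N)-n/2$ edges.
\end{proof}

\end{document}
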